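# A continuum of Calabi quasimorphisms on coadjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caviedes Castro showed that every monotone coadjoint orbit of a compact Lie group carries a Calabi quasimorphism. We show that every coadjoint orbit, monotone or not, carries a continuum of linearly independent ones, with the possible exception of products of spheres of pairwise distinct areas. For $\mathbb{CP}^n$, $n\ge2$, this solves a problem of Fukaya–Oh–Ohta–Ono. We also obtain infinite-dimensional Hofer flats and prove the Tonkonog–Vianna conjecture on non-displaceable tori in $\mathbb{CP}^2$. The quasimorphisms come from filtering the Floer complex by action together with a $p$-adic valuation of the coefficients.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and put $V=\int_M\omega^n$. A quasimorphism $\mu$ on $\widetilde{\mathrm{Ham}}(M)$ defines a functional $\zeta$ on Hamiltonians by
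$$\mu(\phi_H)=\int_0^1\!\!\int_M H_t\,\omega^n\,dt-V\zeta(H).\tag{1}$$
As in [CC], $\mu$ is a *Calabi quasimorphism* if $\zeta(H)=0$ whenever $H$ is supported in a displaceable open set, and
$$\int_0^1\min(H_t-K_t)\,dt\le\zeta(H)-\zeta(K)\le\int_0^1\max(H_t-K_t)\,dt.\tag{2}$$

### Previous results

- Entov and Polterovich [EP1] built Calabi quasimorphisms from field factors of quantum cohomology. Caviedes Castro [CC] found such a factor for coadjoint orbits and deduced existence in the monotone case. Usher [U] gave a deformation-invariant existence criterion that does not need monotonicity.
- Finite families of distinct quasimorphisms are known in some examples, such as quadrics [K]. The dependence of spectral invariants on the coefficient ring is studied in [KaS].
- Fukaya, Oh, Ohta and Ono [FOOO] used bulk deformations to obtain a continuum on certain manifolds, including the monotone $S^2\times S^2$. Bulk deformations also give continua of non-displaceable tori in monotone complete flag manifolds of type A [CKO]. The introduction of [FOOO] lists the existence of infinitely many independent Calabi quasimorphisms on $\mathrm{Ham}(\mathbb{CP}^n)$, $n\geq2$, as an open problem.
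- Tonkonog and Vianna [TV, Conjecture 1.1] conjectured that certain tori $T_r\subset\mathbb{CP}^2$, $0<r\le1/3$, are non-displaceable. They showed that degree-two bulk deformations do not settle this. Using $\mathbb Z/8$ coefficients, they proved that $T_r$ cannot be displaced from the Clifford torus for $r\le1/9$. The case $r<1/3$ is recorded as open in [LZ] (August 2026).

### New results

For a Hamiltonian $SO(3)$-action, let $\Phi:M\to\mathbb R^3$ be the moment map. We normalize it so that for $\xi\in S^2$, the function $\Phi_\xi=\langle\Phi,\xi\rangle$ generates the loop $\gamma_\xi(t)$ of rotations by $2\pi t$ about $\xi$. Put $\rho=|\Phi|$.

**Theorem A.** *Let $M$ be a positive-dimensional coadjoint orbit of a compact connected Lie group, with its Kostant–Kirillov–Souriau form. Assume that $M$ is not a product of one or more 2-spheres of pairwise distinct areas. Then there are a Hamiltonian $SO(3)$-action, an interval $I=[r_1,r_2]$ with $0\le r_1<r_2$, and homogeneous Calabi quasimorphisms $\mu_r$ on $\widetilde{\mathrm{Ham}}(M)$, $r\in I$, such that:*

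1. *$\zeta_r(f\circ\rho)=f(r)$ for every continuous $f$. The $\mu_r$ are linearly independent.*
2. *For each $\gamma\in\pi_1\mathrm{Ham}(M)$, the function $r\mapsto\mu_r(\gamma)$ is affine.*
3. *If $[\omega]=\tau c_1$, then $I=[0,\tau]$ and $\mu_r(\gamma)$ is independent of $r$.*

**Corollary B.** *For such $M$, the group $\mathrm{Ham}(M)$ itself has a continuum of linearly independent Hofer-Lipschitz homogeneous quasimorphisms. The homomorphism $C_c^\infty(r_1,r_2)\to\mathrm{Ham}(M)$, $f\mapsto\phi_{f\circ\rho}$, satisfies*
$$\max|f|\le\|\phi_{f\circ\rho}\|_{\rm Hofer}\le\max f-\min f,$$
*with equality on the right if $M$ is monotone.*

**Corollary C.** *For $n\ge2$, the group $\mathrm{Ham}(\mathbb{CP}^n)$ has a continuum of linearly independent homogeneous Calabi quasimorphisms. The tori $T_r\subset\mathbb{CP}^2$ are non-displaceable for all $0<r\le1/3$.*

Whether the individual quasimorphisms descend to $\mathrm{Ham}$ is left open in [CC]. Proposition 9 shows that in general they do not.

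Theorem A rests on a formula (Theorem 6) that locates the quasi-state of an idempotent at the level $\rho=\max(0,\log|\chi(a)|)$. Here $\chi(a)$ is an eigenvalue of a parametrized Seidel element $a$. This element is divisible by the Dynkin index of the $SO(3)$-subgroup. Varying the absolute value of a prime dividing that index moves the level continuously.

## 2. Floer theory over a valued field

Write $M=G_{\mathbb C}/P$, with $G$ compact semisimple of adjoint type. We always use the $G$-invariant Kähler complex structure $J$, and obtain transversality by perturbing Hamiltonian terms [FHS, Theorem 5.1].

All $J$-spheres are regular, their one-point evaluation maps are submersions, and the nonconstant ones have $c_1\ge2$. So the classical construction of Floer theory over $\mathbb Z$ ([HS], [PSS], [MS, Chapter 12]) applies whether or not $\omega$ is monotone. In particular, discarding a sphere bubble lowers the index by at least 4, just as in the monotone case.

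A *coefficient field* is a complete non-archimedean field $\mathbb K$ with a homomorphism $\mathbb R\to\mathbb K^\times$, $\lambda\mapsto T^\lambda$, such that $|T^\lambda|=\exp(-\lambda)$. **We do not require nonzero integers to have absolute value 1.** Let $\mathcal O$ be the valuation ring and $\mathfrak m$ its maximal ideal.

Since $\mathbb Z\subset\mathcal O$, every Novikov series with integer coefficients converges in $\mathbb K$. It lies in $\mathcal O$ if its exponents are nonnegative. Thus every filtered chain map and chain homotopy of integral Floer theory specializes to $\mathcal O$.

Let $QH=H^*(M;\mathbb Z)\otimes\mathbb K$ be small quantum cohomology, with curves of class $d$ weighted by $T^{\omega(d)}$. Give it the maximum norm in the Schubert basis. This norm is submultiplicative, and we write $QH_{\mathcal O}$ for its unit ball.

We use the convention $\iota_{X_H}\omega=-dH$. A solution $u(s,t)$ of Floer's equation for a homotopy $H_s$, with input orbit $x^-$ and output orbit $x^+$, has topological energy
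$$E(u)=\int H^-(x^-)\,dt-\int H^+(x^+)\,dt+\int u^*\omega=\iint\big(|\partial_su|^2-(\partial_sH_s)(u)\big)\,ds\,dt.\tag{3}$$
It is counted with weight $\pm T^{E(u)}$.

For nondegenerate $H$, let $CF(H)$ be the resulting free $\mathcal O$-complex on the 1-periodic orbits, and $HF(H)$ its homology. The PSS map identifies $HF(H)\otimes\mathbb K$ with $QH$. For $x\in QH$ put
$$c(x,H)=\inf\{\log\|z\|: z\in CF(H)\otimes\mathbb K\text{ is a cycle representing }x\},$$
using the maximum norm in the basis of orbits. Then $c(\lambda x,H)=\log|\lambda|+c(x,H)$ for $\lambda\in\mathbb K$. The class $x$ comes from $HF(H)$ if $c(x,H)<0$, and only if $c(x,H)\le0$.

Specializing the standard integral operations gives the following facts.

**(F1)** For $x\neq0$, the function $c(x,\cdot)$ satisfies (2), so it extends to all $H$. We have $c(x,0)=\log\|x\|$. For mean-zero $H$, it depends only on $\phi_H\in\widetilde{\mathrm{Ham}}$.

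**(F2)** $HF(H)$ is a $QH_{\mathcal O}$-module, compatibly with PSS. For $H\ge K$, continuation gives a module map $HF(H)\to HF(K)$ inducing the identity of $QH$.

**(F3)** The pair-of-pants product and its associativity homotopy are defined over $\mathcal O$ after multiplication by $T^\epsilon$, for any $\epsilon>0$. The product induces the quantum product. In particular $c(xy,H\#K)\le c(x,H)+c(y,K)$.

**(F4)** For $\bar H_t=-H_{-t}$, the complex $CF(\bar H)$ is dual to $CF(H)$. The duality induces the Poincaré pairing on $QH$.

By Smith normal form, a finite free complex over $\mathcal O$ is a direct sum of complexes $\mathcal O$ and $\mathcal O\xrightarrow{\lambda}\mathcal O$. Hence it is acyclic if it is acyclic modulo $\mathfrak m$. The same decomposition and (F4) give
$$c(x,\bar H)=\sup_{y\ne0}\big(\log|\langle x,y\rangle|-c(y,H)\big).\tag{4}$$

## 3. Quasimorphisms and torsion

An idempotent $e\in QH$ has *rank one* if $e\,QH=\mathbb Ke\neq0$. Its character $\chi$ is defined by $xe=\chi(x)e$. Fix such an $e$ throughout §§3–5, and put
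$$D_0=2\log\|e\|,\qquad D=D_0+3,\qquad \zeta(H)=\lim_{k\to\infty}c(e,H^{\#k})/k.$$

**Lemma 1.** *Formula (1) defines a homogeneous Calabi quasimorphism, and $|c(e,H)-\zeta(H)|\le D_0$.*

*Proof.* We follow [EP1]. By (F1) and (F3),
$$c(y,H)\ge c(ey,H)-\log\|e\|=\log|\chi(y)|+c(e,H)-\log\|e\|.$$
Also $\langle e,y\rangle=\chi(y)\langle e,1\rangle$. So (4) gives
$$c(e,H)+c(e,\bar H)\le D_0.\tag{5}$$
Together with subadditivity, this shows that $c(e,\cdot)$ is a quasimorphism of defect at most $D_0$. This gives the estimate, and (2) follows from (F1).

Suppose $H$ is supported in a displaceable compact set $C$. Choose a nondegenerate $K$ whose time-one map displaces $C$. The concatenations $K_\lambda$ of $\lambda H$ with $K$, $0\le\lambda\le1$, are nondegenerate and have the same orbits and actions.

Their differentials and PSS maps are therefore defined over the closure of one countable subfield of $\mathbb K$. That closure has countable value group. So the continuous function $\lambda\mapsto c(1,K_\lambda)$ takes countably many values and is constant. It follows that
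$$c(e,H)\le\log\|e\|+c(1,K)+c(1,\bar K).$$
Applying this to the iterates of $H$ and $\bar H$ gives $\zeta(H)=0$. ∎

The next lemma adapts the argument of Kislev and Shelukhin [KiS] bounding boundary depth by the spectral norm.

**Lemma 2.** *For every nondegenerate $H$, the element $T^De\in QH_{\mathcal O}$ annihilates the torsion of $HF(H)$.*

*Proof.* By (5) there are $u\in HF(H)$ and $u'\in HF(\bar H)$ representing $T^\lambda e$ and $T^{\lambda'}e$, with $\lambda+\lambda'=D_0+1$. Let
$$m:HF(H)\otimes HF(\bar H)\to QH_{\mathcal O}$$
be $T$ times the product. If $z$ is torsion, then $m(z,u')=0$, because $QH_{\mathcal O}$ is free. By associativity,
$$T^De\cdot z=T\,m(u,u')\cdot z=\pm T\,m(z,u')\cdot u=0.\qquad∎$$

## 4. A Mayer–Vietoris inequality

The use of acyclic squares follows Varolgunes [V]. Lemma 4 is close to results of Mak, Sun and Varolgunes [MSV].

### Reduction modulo $\mathfrak m$

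We will work with finitely many nondegenerate Hamiltonians and compact families of nonincreasing homotopies between them, possibly broken at the boundary of the family. To define counts, we perturb these data slightly, keeping the 2-jets of the Hamiltonians along their orbits. For sufficiently small perturbations:

> $(*)$ Every solution has $E\ge0$. Every solution with $E=0$ is close to an $s$-independent solution of the unperturbed problem with $E=0$.

To see this, take solutions with $E\le0$ for perturbations tending to zero. By (3), their geometric energies tend to zero. By Gromov–Floer compactness, a subsequence converges to an $s$-independent solution, with no bubbles and no nonconstant trajectories breaking off. Since $E$ depends only on the asymptotics and the homotopy class, it eventually equals the energy of the limit. The latter is nonnegative by (3). This proves $(*)$.

Call $x(0)$ the *base point* of an orbit $x$. By $(*)$, all the maps and homotopies are defined over $\mathcal O$, and modulo $\mathfrak m$ they preserve base points. The Floer differentials vanish modulo $\mathfrak m$.

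If the unperturbed problem has exactly one zero-energy solution at a given base point, and its linearization is invertible, then the corresponding matrix entry is $\pm1$ modulo $\mathfrak m$. This applies to a continuation map at any orbit near which the homotopy is constant.

### Acyclic squares

Consider a square of chain maps over $\mathcal O$, commuting up to a given homotopy:
$$\begin{array}{ccc}CF(H_{00})&\longrightarrow&CF(H_{01})\\ \downarrow&&\downarrow\\ CF(H_{10})&\longrightarrow&CF(H_{11}).\end{array}$$

**Lemma 3.** *Assume that:*

- *the vertical maps are continuation maps;*
- *the horizontal maps are $QH_{\mathcal O}$-linear on homology and induce multiplication by some $w\in QH$;*
- *modulo $\mathfrak m$, the maps and the homotopy preserve base points, and at each base point either both vertical maps or both horizontal maps are isomorphisms.*

*Then*
$$\max\{c(e,H_{10}),\,c(we,H_{01})\}\ge c(e,H_{00})-D.$$

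*Proof.* Modulo $\mathfrak m$, the total complex of the square splits over base points into acyclic summands. So it is acyclic over $\mathcal O$, and
$$HF(H_{00})\to HF(H_{10})\oplus HF(H_{01})\to HF(H_{11})$$
is exact.

Let $R$ exceed the maximum in the statement. Choose $x\in HF(H_{10})$ and $y\in HF(H_{01})$ representing $T^Re$ and $T^Rwe$. Their images in $HF(H_{11})$ differ by torsion. By Lemma 2, the images of $T^De\cdot x$ and $T^De\cdot y$ agree.

This pair therefore comes from a class in $HF(H_{00})$, and that class represents $T^{R+D}e$. Hence $c(e,H_{00})\le R+D$. ∎

From now on fix a homomorphism $SO(3)\to G$. The resulting action preserves $J$. Extend $\zeta$ to continuous functions using (2).

**Lemma 4.** *There is $r\ge0$ such that $\zeta(f\circ\rho)=f(r)$ for all continuous $f$.*

*Proof.* A homogeneous quasimorphism is additive on commuting elements. So $f\mapsto\zeta(f\circ\rho)$ is integration against a probability measure.

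Suppose its support contains two points. Then there are $0<t_1<t_2$ and smooth $f,g\ge0$, supported in $[0,t_1)$ and $(t_2,\infty)$ respectively, with $\zeta(f\circ\rho)$ and $\zeta(g\circ\rho)$ as large as we like. We take $f$ constant near $0$. Put
$$H_{ij}=h-i(f\circ\rho+p_1)-j(g\circ\rho+p_2),\qquad i,j\in\{0,1\}.$$
Here $h,p_1,p_2$ are small generic time-dependent functions, with $p_1,p_2\ge0$ supported in $\{\rho\le t_1\}$ and $\{\rho\ge t_2\}$ respectively. We choose them so that all four Hamiltonians are nondegenerate and $\rho$ varies by less than $(t_2-t_1)/2$ along their time-one trajectories.

Orbits based in $\{\rho\le(t_1+t_2)/2\}$ avoid $\{\rho\ge t_2\}$. At these base points the horizontal continuation maps are isomorphisms modulo $\mathfrak m$. At all other base points the vertical ones are.

Lemma 3 with $w=1$, together with Lemma 1, now bounds $\min\{\zeta(f\circ\rho),\zeta(g\circ\rho)\}$ independently of $f$ and $g$. This is a contradiction. ∎

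## 5. Locating the quasi-state

A cycle in the based loop group $\Omega G$ defines, by clutching, a family of $M$-bundles over $S^2$. Count holomorphic sections in this family, weighted by $T$ to the power of the coupling class. This defines Savelyev's extension [Sa] of the Seidel homomorphism [Se],
$$S:H_*(\Omega G;\mathbb Z)\to QH.$$
It is additive and takes the Pontryagin product to the quantum product; see also [C], [GMP]. We only need cycles of dimension 0 and 2, and overall signs will not matter. Set
$$a=S\big([\,S^2\ni\xi\mapsto\gamma_\xi\,]\big).$$

For $\epsilon>0$, let $\rho_\epsilon$ be a smooth function of $\rho^2$ with $\rho\le\rho_\epsilon\le\rho+\epsilon$, equal to $\rho$ on $\{\rho\ge\epsilon\}$.

On $\{\rho>0\}$ put $\mathbf n=\Phi/\rho$. The flow of $\rho$ there is $p\mapsto\gamma_{\mathbf n(p)}(t)p$. It preserves $\Phi$ and is 1-periodic.

Let $\Delta\subset(0,1)$ be a closed interval, and let $\beta(t)\ge0$ be supported in $\Delta$ with integral 1. If $H_t=0$ for $t\in\Delta$, put
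$$H'=H-\beta\rho_\epsilon.$$
An orbit $x$ of $H$ rests at some point $p$ during $\Delta$. If $\rho(p)>\epsilon$, inserting the closed orbit of $-\rho$ through $p$ gives an orbit $x'$ of $H'$ with the same base point. Every orbit of $H'$ lying in $\{\rho>\epsilon\}$ arises in this way.

**Proposition 5.** *Suppose $H$ and $H'$ are nondegenerate. There is a chain map $A:CF(H)\to CF(H')$ over $\mathcal O$ with the following properties.*

1. *It is $QH_{\mathcal O}$-linear on homology and induces multiplication by $\pm a$ on $QH$.*
2. *For two such Hamiltonians $H\ge K$, it commutes with continuation up to a homotopy over $\mathcal O$. Modulo $\mathfrak m$, both $A$ and this homotopy preserve base points.*
3. *If $\rho(p)>\epsilon$, then $Ax\equiv\pm x'\pmod{\mathfrak m}$.*

*Proof.* **Construction.** Let $g_\xi(t)=\gamma_\xi(\int_0^t\beta)$, which is the identity for $t\notin\Delta$. Since $g_\xi$ preserves $J$, it identifies the Floer equation of $H$ with that of
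$$H^\xi=\beta\Phi_\xi+H\circ g_\xi^{-1}=H+\beta\Phi_\xi.$$
When $H$ is perturbed for regularity, we use the first expression. The orbits of $H^\xi$ are $x^\xi=g_\xi x$. Their orientation lines are trivial over the simply connected parameter space $S^2$.

The action of $x^\xi$ is locally constant in $\xi$. Indeed, its derivative in a direction $\eta\perp\xi$ is $\langle\int\beta\,\Phi(x^\xi)\,dt,\eta\rangle$, and the averaged vector is parallel to $\xi$. Thus $E$ is locally constant in families, and $(*)$ applies.

Choose a cutoff $\kappa(s)$ increasing from 0 to 1, and consider the homotopies
$$H^\xi_s=H'+(1-\kappa(s))\,\beta\,(\Phi_\xi+\rho_\epsilon)$$
from $H^\xi$ to $H'$. They are nonincreasing because $\Phi_\xi+\rho_\epsilon\ge0$. Define $Ax$ by counting rigid pairs $(\xi,u)$, where $u$ solves the continuation equation with input $x^\xi$.

The parameter space is closed, and the input Floer data are all identified with one regular datum. So the ends of the one-dimensional moduli spaces give exactly the chain map equation.

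**Proof of 1.** The module action is defined by an incidence condition at a marked point. Place that point on the line $t=0$, where $g_\xi$ is the identity. Moving it from one end of the cylinder to the other gives a homotopy over $\mathcal O$ that proves linearity.

Gluing PSS caps to both ends gives the family of bundles clutched by the loops $g_\xi$. The functions $\Phi_\xi$ have mean zero, so the total weight is given by the coupling class. Thus the unit maps to $\pm a$.

**Proof of 2.** Use the nonincreasing homotopies
$$H+\kappa(s+l)(K-H)+\beta\big((1-\kappa(s-l))\Phi_\xi-\kappa(s-l)\rho_\epsilon\big),\qquad l\in\mathbb R.$$
As $l\to\pm\infty$, they break into the two composites. The assertion about base points follows from $(*)$.

**Proof of 3.** By (3), an unperturbed zero-energy solution is $s$-independent, and $\beta(\Phi_\xi+\rho_\epsilon)$ vanishes along it. There is exactly one with input $x$, namely
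$$\xi=\xi_0:=-\mathbf n(p),\qquad u=x^{\xi_0}=x'.$$
We must show that its parametrized linearization is invertible.

*Injectivity.* Near this solution, for $t\in\Delta$,
$$\Phi_\xi+\rho_\epsilon=\tfrac{\rho}{2}\,|\mathbf n+\xi|^2.$$
So for every $s$, the pair $(x',\xi_0)$ is a critical point of the action of $H_s^\xi$, viewed as a function of both the loop and $\xi$. Let $q_s$ be its second-order Taylor term.

A kernel element is a pair $(v,\eta)$, where $\eta\in T_{\xi_0}S^2$ and $v(s)$ is a vector field along $x'$. It satisfies $\partial_sv=-\nabla_vq_s(v,\eta)$, with $v(-\infty)=\partial_\eta x^\xi$ and $v(+\infty)=0$. Therefore
$$\frac d{ds}q_s(v,\eta)=-\|\partial_sv\|_{L^2}^2-\kappa'(s)\int\beta\,\frac\rho2\,|d\mathbf n(v)+\eta|^2\,dt.$$
The function $q_s(v,\eta)$ tends to $0$ at $+\infty$. It also tends to $0$ at $-\infty$, because the action of $x^\xi$ is constant in $\xi$. Hence both terms on the right vanish identically. The first gives $v=0$, and the second then gives $\eta=0$.

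*Index.* Along $x'$, the linearized flows of $H^{\xi_0}$ and $H'$ differ by a loop. This loop is the linearization at $p$ of the circle action generated by $\Phi_{\xi_0}+\rho$.

That action fixes $\mathbf n^{-1}(-\xi_0)$ pointwise. The map $\mathbf n$ is a submersion, and it intertwines the action with the weight-one rotation of $S^2$. So there is exactly one nonzero weight at $p$, and it is $\pm1$.

The operator for fixed $\xi$ thus has index $\pm2$, and the parametrized operator has index $0$ or $4$. Being injective, it has index $0$ and is invertible. ∎

**Theorem 6.** *For any coefficient field and any rank one idempotent with character $\chi$,*
$$\zeta(f\circ\rho)=f(r),\qquad r=\max\{0,\log|\chi(a)|\}.$$

*Proof.* Let $r$ be given by Lemma 4, and write $\ell=\log|\chi(a)|\in[-\infty,\infty)$. Fix $\epsilon>0$ and $k\ge1$.

Choose bumps $\beta_0,\dots,\beta_k$ as above, supported in disjoint time intervals $\Delta_0,\dots,\Delta_k$. Let $h$ be a small generic Hamiltonian supported in $\Delta_0$, so that all the Hamiltonians
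$$h_i=h-(\beta_1+\dots+\beta_i)\rho_\epsilon,\qquad0\le i\le k,$$
are nondegenerate. Below, $C$ denotes constants depending only on $e$.

Composing $k$ maps from Proposition 5 gives a map $CF(h_0)\to CF(h_k)$ over $\mathcal O$ inducing $\pm a^k$. So $c(a^ke,h_k)\le c(e,h_0)$. By Lemma 1,
$$k\ell-k\zeta(\rho_\epsilon)\le C.$$
Letting $k\to\infty$ and then $\epsilon\to0$ gives $\ell\le r$. This finishes the proof if $r=0$.

Suppose $r>0$, and take $4\epsilon<r$. Choose a smooth $f\ge0$ supported in $(4\epsilon,\infty)$, with $f(r)$ large. Put
$$K_i=h_i-\beta_0\,f\circ\rho-p_0.$$
Here $p_0\ge0$ is small, supported in the time interval $\Delta_0$, zero on $\{\rho\le3\epsilon\}$, and otherwise generic, so that every $K_i$ is nondegenerate. We take $h$ and $p_0$ so small that $\rho$ varies by less than $\epsilon$ along all time-one trajectories.

Composing the $k$ squares of Proposition 5(2) gives a square with top row $h_0,h_k$ and bottom row $K_0,K_k$. We check the last hypothesis of Lemma 3.

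- Orbits based in $\{\rho\le2\epsilon\}$ stay in $\{\rho<3\epsilon\}$, where $K_i=h_i$. Here the vertical maps are isomorphisms modulo $\mathfrak m$.
- All other orbits stay in $\{\rho>\epsilon\}$. Here the horizontal maps are isomorphisms modulo $\mathfrak m$, by Proposition 5(3).

Lemmas 3 and 1 now give
$$\max\{-f(r),\,k(\ell-r)\}\ge-C.$$
Take $f(r)>C$ and let $k\to\infty$. Then $\ell\ge r$. ∎

## 6. Moving the level

Fix a prime $p$ and an extension $v$ of the $p$-adic valuation to $\overline{\mathbb Q}$. For $\alpha\ge0$, define a norm on the ring $\overline{\mathbb Q}[T^{\mathbb R}]$ of finite sums by
$$\Big|\sum z_\lambda T^\lambda\Big|_\alpha=\max_{z_\lambda\neq0}\exp\big(-\lambda-\alpha v(z_\lambda)\big).$$
It is multiplicative by Gauss's lemma. For a fixed nonzero sum, its logarithm is continuous and convex in $\alpha$.

Let $\mathbb K_\alpha$ be the completed fraction field. It is a coefficient field. The field $\mathbb K_0$ is the usual Novikov field over $\overline{\mathbb Q}$, which is algebraically closed.

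The orbit $M$ is a product of positive-dimensional orbits of simple groups. In this section, assume that one of these groups, $G_1$, has rank at least 2. Let $SO(3)\to G_1$ be the principal homomorphism, which exists because $G_1$ is adjoint.

Its Dynkin index $j$ is the degree on $\pi_3$ of the map of universal covers. It equals $|h|^2/|\theta^\vee|^2$, where $h$ is the sum of the positive coroots and $\theta$ is the highest root. Since $\theta(h)\ge4$ and $\theta(\theta^\vee)=2$, Cauchy–Schwarz gives $j\ge4$. **We choose $p$ dividing $j$.**

We use two results from Schubert calculus.

**(Q1)** The structure constants of $QH$ in the Schubert basis are finite sums of powers of $T$ with nonnegative coefficients. The product of two Schubert classes is never zero [FW, Theorem 9.1].

**(Q2)** Chow [C, Theorems 1.1 and 1.2] identifies $S$, for a simply connected simple group, with Peterson's map. The generator of $H_2(\Omega\widetilde G_1)$ is the affine Schubert class of $s_0=s_\theta t_{-\theta^\vee}$, and its image is
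$$b=T^{-\omega(\theta^\vee)}\sigma_u.$$
Here $u$ is the minimal representative of $s_\theta W_P$, and the Schubert class $\sigma_u$ has complex codimension $c_1(\theta^\vee)-1$.

For example, on $\mathbb{CP}^n$ the class $b$ is the inverse of the hyperplane class. If $M$ has other factors, we tensor $b$ with their units, as in the product formula.

The map $(\xi,t)\mapsto\gamma_{\xi_0}(t)^{-1}\gamma_\xi(t)$ lifts to a degree $\pm1$ map $S^3\to SU(2)$, because the $\gamma_\xi$ lift to the meridians from $1$ to $-1$. Hence
$$a=\pm j\,S(\gamma_{\xi_0})\,b.$$
The loop $\gamma_{\xi_0}^2$ is contractible, so $|\chi(S(\gamma_{\xi_0}))|=1$. Thus, over every coefficient field,
$$|\chi(a)|=|j\,\chi(b)|.\tag{6}$$

The next lemma is a quantitative form of the Euler class argument of [CC].

**Lemma 7.** *The number $r_2=\lim_k\frac1k\log\|b^k\|_0$ is positive. There is a rank one idempotent $e$ over $\mathbb K_0$ with $\log|\chi(b)|_0=r_2$.*

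*Proof.* Let $\sigma$ be a Schubert divisor class of the first factor. Write $u=s_\theta w$ with $w\in W_P$. In the quantum Chevalley formula [FW, Theorem 10.1] for $\sigma\sigma_u$, the root $w^{-1}\theta$ contributes a positive multiple of $T^{\omega(\theta^\vee)}\cdot1$. Indeed, $us_{w^{-1}\theta}=w\in W_P$, and the length condition holds by (Q2).

Positivity then gives
$$1\le\|(\sigma b)^k\|_0\le\|\sigma^k\|_0\|b^k\|_0.$$
The classical power $\sigma^{n+1}$ vanishes, so the quantum power satisfies $\|\sigma^{n+1}\|_0<1$. Hence $r_2>0$.

Let $\mathcal E=\sum_w\sigma_w\check\sigma_w$ be the quantum Euler class, where $\{\check\sigma_w\}$ is the dual Schubert basis. It satisfies $\langle\mathcal E,x\rangle=\operatorname{tr}(x)$, the trace of multiplication by $x$. So $\mathcal E$ annihilates all nilpotents.

On a local factor of $QH$ that is not a field, $\mathcal E$ is therefore a non-unit, hence nilpotent, hence of square zero. Since $\mathbb K_0$ is algebraically closed,
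$$\mathcal E^2b^k=\sum_e\chi_e(\mathcal E)^2\chi_e(b)^k\,e,$$
where the sum runs over rank one idempotents.

By (Q1) there is $\delta>0$ such that $\|xy\|_0\ge\delta\|x\|_0\|y\|_0$ for all $x,y$ with nonnegative coefficients, since no cancellation occurs. So $\|\mathcal E^2b^k\|_0$ also has exponential growth rate $r_2$. Hence some $e$ has $\log|\chi_e(b)|_0\ge r_2$. The reverse inequality holds for every character. ∎

Let $b_0T^{-r_2}$, with $b_0\in\overline{\mathbb Q}^\times$, be the leading term of $\chi(b)$.

**Lemma 8.** *There are $\alpha_0>0$ and a sequence $x_k\in H^*(M;\mathbb Z)\otimes\overline{\mathbb Q}[T^{\mathbb R}]$ that converges, for each $\alpha\in[0,\alpha_0]$, to a rank one idempotent $e_\alpha$ over $\mathbb K_\alpha$. Its character satisfies*
$$\log|\chi_\alpha(a)|_\alpha=r_2-\alpha\,v(jb_0),\qquad v(jb_0)>0.\tag{7}$$
*If $[\omega]=\tau c_1$, then $r_2=\tau$, the sequence can be taken constant, and $\alpha_0$ is arbitrary.*

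*Proof.* Let $x_0$ be a finite truncation of $e$, and put
$$\eta_\alpha=\|x_0^2-x_0\|_\alpha\max(1,\|x_0\|_\alpha).$$
For a sufficiently accurate truncation, the inequalities
$$\eta_\alpha<1,\qquad\max\big\{\eta_\alpha\|b\|_\alpha,\ |\operatorname{tr}(bx_0)-b_0T^{-r_2}|_\alpha\big\}<|b_0T^{-r_2}|_\alpha\tag{8}$$
hold at $\alpha=0$, and $\|x_0-e\|_0<1$. By continuity, (8) holds on some interval $[0,\alpha_0]$.

Define $x_{k+1}=3x_k^2-2x_k^3$ and $\delta_k=x_k^2-x_k$. Then
$$x_{k+1}-x_k=\delta_k(1-2x_k),\qquad\delta_{k+1}=\delta_k^2(4\delta_k-3).$$
So $x_k$ converges over $\mathbb K_\alpha$ to an idempotent $e_\alpha$ with $\|e_\alpha-x_0\|_\alpha\le\eta_\alpha$. We have $e_0=e$, since $(e_0-e)^3=e_0-e$ and $\|e_0-e\|_0<1$.

The traces $\operatorname{tr}(x_k)$ converge to 1 in $\mathbb K_0$, so their $T^0$-coefficients eventually equal 1. In $\mathbb K_\alpha$ they converge to the integer $\operatorname{rank}e_\alpha$. Comparing $T^0$-coefficients shows that this rank is 1.

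Now $\chi_\alpha(b)=\operatorname{tr}(be_\alpha)$, and $|\operatorname{tr}y|_\alpha\le\|y\|_\alpha$ for all $y$. So (8) gives
$$\log|\chi_\alpha(b)|_\alpha=r_2-\alpha v(b_0).$$
Since $b$ has integer coefficients, $|\chi_\alpha(b)|_\alpha^k\le\|b^k\|_\alpha\le\|b^k\|_0$. This forces $v(b_0)\ge0$. As $v(j)>0$, formula (7) follows from (6).

Suppose $[\omega]=\tau c_1$. The classes $T^{-\tau\operatorname{codim}_{\mathbb C}\sigma_w}\sigma_w$ have integer structure constants. So every idempotent over $\mathbb K_0$ is a $\overline{\mathbb Q}$-linear combination of them, and we may take $x_k=e$. The class $b$ is $T^{-\tau}$ times one of these classes, so $\chi(b)=b_0T^{-\tau}$ exactly. Thus (7) holds for every $\alpha$. ∎

## 7. Proofs of the main results

### Proof of Theorem A

If some simple factor has rank at least 2, use Lemma 8.

Otherwise $M$ is a product of spheres, with areas $A_i$ and point classes $\sigma_i$. By hypothesis we may assume $A_1=A_2$. Let $SO(3)$ act diagonally on the first two factors, and take
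$$p=2,\qquad e=\prod_i\tfrac12\big(1+T^{-A_i/2}\sigma_i\big).$$
Since $\sigma_i^2=T^{A_i}$, this is a rank one idempotent over every $\mathbb K_\alpha$. By (Q2) and additivity,
$$a=\pm S(\gamma_{\xi_0})\,T^{-A_1}(\sigma_1+\sigma_2),\qquad\text{so}\qquad\log|\chi(a)|_\alpha=A_1/2-\alpha.$$
Thus the conclusions of Lemma 8 hold here too, with $r_2=A_1/2$ and slope $-1$.

In both cases, $r(\alpha)=\log|\chi_\alpha(a)|_\alpha$ is affine and strictly decreasing, with $r(0)=r_2>0$. Choose $\alpha_0$ so that $r_1:=r(\alpha_0)\ge0$. In the monotone case, choose it so that $r_1=0$. Let $\mu_{r(\alpha)}$ be the quasimorphism given by Lemma 1 for $(\mathbb K_\alpha,e_\alpha)$.

**Part 1.** Theorem 6 gives $\zeta_r(f\circ\rho)=f(r)$. In particular $I\subset\rho(M)$. We can prescribe $f$ at finitely many points of $I$, and adjust it elsewhere so that $f\circ\rho$ is smooth and has mean zero. By (1), the $\mu_r$ are linearly independent.

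**Part 2.** Let $H$ be a mean-zero Hamiltonian generating the loop $\gamma$. The manifold $M$ has a Morse function with only even indices. Compose $H^{\#k}$ with a small multiple of it.

All orbits of the resulting Hamiltonian have the same parity, so its Floer differential vanishes. Its PSS map is a matrix $P_k$ of integral Novikov series, independent of $\alpha$. Hence
$$\zeta_{r(\alpha)}(H)=\lim_{k\to\infty}\tfrac1k\log\|P_ke_\alpha\|_\alpha.\tag{9}$$

Truncate $P_k$ and use the approximating sequence of Lemma 8. This exhibits $\alpha\mapsto\log\|P_ke_\alpha\|_\alpha$ as a pointwise limit of convex functions. So (9) is convex in $\alpha$. The same argument applies to $\gamma^{-1}$, which changes the sign of (9). Therefore (9) is affine.

**Part 3.** In the monotone case, $e_\alpha=e$ is a finite sum. Choose a positive integer $N$ such that the coefficients of $Ne$ are algebraic integers. Then
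$$\|P_ke\|_\alpha\le\exp(\alpha v(N))\,\|P_ke\|_0.$$
By (9), $\zeta_{r(\alpha)}(H)\le\zeta_{r(0)}(H)$. Applying this to $\gamma^{-1}$ gives equality. ∎

### Proof of Corollary B

For $r_1<r<r_2$ put
$$\nu_r=\zeta_r-\frac{r_2-r}{r_2-r_1}\zeta_{r_1}-\frac{r-r_1}{r_2-r_1}\zeta_{r_2}.$$
This is a homogeneous quasimorphism on $\widetilde{\mathrm{Ham}}(M)$. By Theorem A(2) it vanishes on the central subgroup $\pi_1\mathrm{Ham}(M)$, so it descends to $\mathrm{Ham}(M)$.

By (2), $|\nu_r(\phi)|\le\|\phi\|_{\rm Hofer}$. Also $\nu_r(\phi_{f\circ\rho})=f(r)$ for $f\in C_c^\infty(r_1,r_2)$. This gives linear independence and the lower bound. The upper bound is the Hofer length of the flow.

In the monotone case every difference $\zeta_r-\zeta_{r'}$ descends. Hence $\|\phi_{f\circ\rho}\|_{\rm Hofer}\ge f(r)-f(r')$ for all $r,r'\in I$, which gives equality. ∎

### Proof of Corollary C

At $\alpha=0$, the function $c(1,\cdot)$ is the usual characteristic-zero spectral invariant. On $\mathbb{CP}^n$, its homogenization vanishes on $\pi_1\mathrm{Ham}$ [EP1].

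Since $c(e,\cdot)\le c(1,\cdot)+\log\|e\|$, the functional $\zeta_\tau$ is nonpositive on all mean-zero loops. It therefore vanishes on them. By Theorem A(3), every $\mu_r$ descends to $\mathrm{Ham}(\mathbb{CP}^n)$.

Now take $\mathbb{CP}^2$ with lines of area 1, so that $\tau=1/3$. The principal $SO(3)$ is the standard real subgroup. For $|z|=1$ and a suitable axis $\xi$,
$$\rho=\sqrt{1-|z_0^2+z_1^2+z_2^2|^2},\qquad\Phi_\xi=2\operatorname{Im}(\bar z_1z_2).$$
The tori of [TV] are
$$T_r=\{\rho=r,\ \Phi_\xi=0\};$$
see [LZ, §3] for these coordinates.

The functions $\rho^2$ and $\Phi_\xi$ Poisson commute. So on functions of $(\rho,\Phi_\xi)$, the functional $\zeta_r$ is a probability measure on $\mathbb R^2$. By Theorem A it is supported on $\{r\}\times\mathbb R$.

For $\delta>0$, each of the sets $\{\Phi_\xi\ge\delta\}$ and $\{\Phi_\xi\le-\delta\}$ is displaced by a rotation. So the measure is the point mass at $(r,0)$.

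If $T_r$ were displaceable, so would be a neighbourhood of it. A bump function of $(\rho,\Phi_\xi)$ supported there and equal to 1 on $T_r$ would then have both $\zeta_r=0$ and $\zeta_r=1$. ∎

## 8. Descent can fail

**Proposition 9.** *On the monotone flag manifold $\mathrm{Fl}(1,2;\mathbb C^4)$, neither the $\mu_r$ nor the quasimorphisms of [CC] descend to $\mathrm{Ham}$.*

*Proof.* We use a Fano degeneration due to Weber and Wiśniewski; see [L]. The flag manifold is the bundle $\mathbb P(\Omega^1_{\mathbb P^3}(2))$ of rank one quotients. There is an extension
$$0\to\mathcal O_{\mathbb P^3}\to\Omega^1_{\mathbb P^3}(2)\to N(1)\to0,$$
where $N$ is the null-correlation bundle. Scaling the extension class to zero deforms the flag manifold to $X=\mathbb P(\mathcal O_{\mathbb P^3}\oplus N(1))$.

Let $x$ be the tautological class and $y$ the hyperplane class of $\mathbb P^3$. Then $c_1(X)=3x+2y$, which is ample because $N(1)$ is globally generated. By Moser's theorem, $X$ with a Kähler form in the class $c_1$ is symplectomorphic to the monotone flag manifold with $\tau=1$.

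Take this form invariant under the circle that scales one summand. The action is semifree. Choose its Hamiltonian $h$ with minimum 0 on the section $\mathbb P(\mathcal O_{\mathbb P^3})$, which has complex codimension 2. Then $h(X)=[0,3]$.

The reduced space at level $t$ is $\mathbb P(N(1))$, with class $tx+2y$. From $c(N(1))=1+2y+2y^2$ we get
$$(tx+2y)^4=16\,t(t+1)(t+2).$$
By the Duistermaat–Heckman theorem, the mean of $h$ is $283/125$.

By [EP2], the special fibre of a Hamiltonian circle action on a monotone manifold is superheavy for every nonzero idempotent. When $[\omega]=c_1$, its level is $\min h$ plus the sum of the absolute values of the weights at the minimum. Here that level is 2.

So $\zeta(h)=2$ for all the usual spectral quasimorphisms, including $\mu_\tau$. By (1), their value on this loop is $33V/125\ne0$. By Theorem A(3), the same holds for every $\mu_r$. ∎

We make no claim about products of spheres of pairwise distinct areas, the case excluded from Theorem A.

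## References

- [C] C. H. Chow, *Peterson–Lam–Shimozono's theorem is an affine analogue of quantum Chevalley formula*, arXiv:2110.09985.
- [CC] A. Caviedes Castro, *Calabi quasimorphisms for monotone coadjoint orbits*, arXiv:1507.06511.
- [CKO] Y. Cho, Y. Kim, Y.-G. Oh, *A critical point analysis of Landau–Ginzburg potentials with bulk in Gelfand–Cetlin systems*, Kyoto J. Math. 61 (2021).
- [EP1] M. Entov, L. Polterovich, *Calabi quasimorphism and quantum homology*, arXiv:math/0205247.
- [EP2] M. Entov, L. Polterovich, *Rigid subsets of symplectic manifolds*, arXiv:0704.0105.
- [FHS] A. Floer, H. Hofer, D. Salamon, *Transversality in elliptic Morse theory for the symplectic action*, Duke Math. J. 80 (1995).
- [FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Spectral invariants with bulk, quasimorphisms and Lagrangian Floer theory*, arXiv:1105.5123.
- [FW] W. Fulton, C. Woodward, *On the quantum product of Schubert classes*, J. Algebraic Geom. 13 (2004).
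- [GMP] E. González, C. Y. Mak, D. Pomerleano, *Coulomb branch algebras via symplectic cohomology*, arXiv:2305.04387.
- [HS] H. Hofer, D. Salamon, *Floer homology and Novikov rings*, The Floer Memorial Volume, 1995.
- [K] Y. Kawamoto, *Homogeneous quasimorphisms, $C^0$-topology and Lagrangian intersection*, arXiv:2006.07844.
- [KaS] Y. Kawamoto, E. Shelukhin, *Spectral invariants over the integers*, arXiv:2310.19033.
- [KiS] A. Kislev, E. Shelukhin, *Bounds on spectral norms and barcodes*, Geom. Topol. 25 (2021).
- [L] Q. Li, *Fano deformation rigidity of rational homogeneous spaces of submaximal Picard numbers*, Math. Ann. 383 (2022).
- [LZ] H. Lou, S. Zhang, *Explicit Hamiltonian classification in the $F_4(0)$ toric degeneration of $\mathbb{CP}^2$*, arXiv:2608.04535.
- [MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.
- [MSV] C. Y. Mak, Y. Sun, U. Varolgunes, *A characterization of heaviness in terms of relative symplectic cohomology*, arXiv:2301.12625.
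- [PSS] S. Piunikhin, D. Salamon, M. Schwarz, *Symplectic Floer–Donaldson theory and quantum cohomology*, Contact and Symplectic Geometry, Cambridge, 1996.
- [Sa] Y. Savelyev, *Quantum characteristic classes and the Hofer metric*, Geom. Topol. 12 (2008).
- [Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, GAFA 7 (1997).
- [TV] D. Tonkonog, R. Vianna, *Low-area Floer theory and non-displaceability*, arXiv:1511.00891.
- [U] M. Usher, *Deformed Hamiltonian Floer theory, capacity estimates, and Calabi quasimorphisms*, arXiv:1006.5390.
- [V] U. Varolgunes, *Mayer–Vietoris property for relative symplectic cohomology*, arXiv:1806.00684.
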